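\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cc}{\mathbf c}
\newcommand{\G}{\mathbb G}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\sP}{\mathsf P}
\newcommand{\sE}{\mathsf E}
\newcommand{\A}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}

\title{Phases and Gaussian free field limit of random Lipschitz functions on the honeycomb lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

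\begin{abstract}
We consider integer-valued one-Lipschitz functions on the honeycomb lattice, with zero boundary values and a weight $\cc\ge1$ per flat edge. Karrila proved that the variance is of logarithmic order for $\cc\le2$ and bounded for $\cc>2+\sqrt3$. We show that for every $\cc\ge1$, either the variance is bounded, or the function converges to a positive multiple of the Dirichlet Gaussian free field and the variance is asymptotic to a multiple of the logarithm. The free field alternative holds for $1\le\cc\le7/3$, which passes the threshold $2$ of Lammers' delocalization argument. The variance is bounded for $\cc\ge3.67$.
\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{Background and main results}
An integer-valued height function in the plane is expected either to stay flat or to look like a Gaussian free field (GFF) on large scales. We prove this for random Lipschitz functions on the honeycomb lattice $\G=(\mathbb V,\mathbb E)$.

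For a finite $D\subset\mathbb V$, let $\sP_D$ be the probability measure on functions $f:\mathbb V\to\Z$ that vanish outside $D$ and change by at most one along each edge, with
\[
\sP_D[f]\ \propto\ \cc^{-\#\{\langle x,y\rangle\in\mathbb E\,:\,f(x)\ne f(y)\}},\qquad \cc\ge1 .
\]
Karrila \cite[Theorem 1.1]{Kar} showed that $\Var_D(f(x))$ lies between two constant multiples of $\log d_\G(x,D^c)$ when $\cc\le2$, and is bounded when $\cc>2+\sqrt3$. He conjectured convergence to the GFF in the first regime.

Let $f_\delta(z)$ be the value of $f$ at the vertex nearest to $z/\delta$, and write $f_\delta(g)=\int f_\delta g$. Let $\Phi_\Omega$ be the GFF in $\Omega$, whose covariance is the inverse of the Dirichlet Laplacian $-\Delta$.

\begin{theorem}\label{thm:main}
For every $\cc\ge1$, exactly one of the following holds.

\smallskip\noindent\emph{(Loc)} $\Var_D(f(x))$ is bounded, uniformly in $D$ and $x$.

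\smallskip\noindent\emph{(GFF)} There is $\sigma=\sigma(\cc)>0$ with the following two properties.
\begin{itemize}
\item[(a)] Let $\Omega$ be a bounded domain with smooth boundary and sample $f$ from $\sP_{\mathbb V\cap\delta^{-1}\Omega}$. As $\delta\to0$, $f_\delta$ converges in law to $\sigma\Phi_\Omega$ in $H^{-\epsilon}(\R^2)$, for every $\epsilon>0$.
\item[(b)] As $d=d_\G(x,D^c)\to\infty$, uniformly over finite $D$ with connected complement,
\[
\Var_D(f(x))=\Big(\frac{\sigma^2}{2\pi}+o(1)\Big)\log d .
\]
For arbitrary finite $D$, the ratio $\Var_D(f(x))/\log d$ lies between $\frac{\sigma^2}{2\pi}-o(1)$ and $\frac{\sigma^2}{\pi}+o(1)$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:range}
The set of $\cc\ge1$ for which \emph{(GFF)} holds is closed, contains $[1,7/3]$, and is contained in $[1,3.67)$.
\end{theorem}

This proves the conjecture on the honeycomb lattice and enlarges both parameter ranges of \cite{Kar}. We do not prove that the set in Theorem~\ref{thm:range} is an interval, so uniqueness of the transition remains open. We do not compute $\sigma$, and we do not treat the other cubic lattices of \cite{Kar}.

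\paragraph{Related literature}
Lammers \cite{Lam1} proved qualitative delocalization for $\cc\le2$ on periodic cubic planar graphs. Dichotomies between bounded and logarithmic variance, modelled on \cite{DST}, appear in \cite{DHLRR,Lam2,Kar}. On the triangular lattice, logarithmic variance for $1\le\cc\le\sqrt2$ is due to \cite{DGPS,GM,GL}.

The closest scaling limits are those of the OpenAI preprints \cite{OA1,OA2}, which obtain the Dirichlet GFF on the triangular lattice in that range, using a two-spin representation of the heights. That representation is not exact on the honeycomb lattice, where heights modulo four can wind around a face. For the six-vertex model, GFF limits were obtained in \cite{DKLM,ADHLM}.

\paragraph{Core ideas and their sources}
Part I shows that the model is either localized or satisfies a uniform circuit estimate. For $\cc\le2$ we quote this estimate from \cite{Kar}. For $\cc\ge2$ we adapt the symmetric quadrilaterals and boundary pushing of \cite{Kar,DHLRR}, using the fact that $|f|$ itself is then positively associated.

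The range $\cc\le7/3$ needs a new argument. Lammers couples two percolations so that they cannot cross. When $\cc>2$ his coupling fails at saddle points. We sum out one sublattice, which creates slack elsewhere, and trade this slack against the saddles by an explicit inequality of Aizenman--Grimmett type \cite{AG}.

Part II follows the plan of \cite{OA1,OA2}: reflection positivity in three directions identifies the full-plane covariance, and analytic continuation in the positions of boundary pieces transfers the result to domains. Analytic translation also appears in \cite{DKLM}. Our full-plane step is different. The covariance comes from a concavity property, related to the monotonicity used in \cite{AD}. Gaussianity comes from a martingale approximation in the spirit of \cite{KV} and from Newman's inequality \cite{New}.

\part{The two phases}

\section{Basic properties of the model}

Embed $\G$ so that the bipartite class of the origin is the lattice $\Lambda$ generated by $(1,0)$ and $(1/2,\sqrt3/2)$. There are symmetry axes in all directions that are multiples of $30^\circ$. Half-planes and rectangles have sides in such directions, and we ignore the bounded shifts needed to turn a line into an axis. We write $B(x,r)$ for Euclidean balls, $B_r=B(0,r)$, and $\A(x,r)=B(x,2r)\setminus B(x,r)$. Scales are assumed large, and $c,C$ are positive constants.

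Consecutive vertices of a path are adjacent, and those of a $*$-path share a face. These two notions are dual for crossings of rectangles and annuli. Circuits in an annulus are understood to surround its hole. A face has diameter three, so:
\begin{equation}\label{eq:face}
\parbox{0.85\textwidth}{on a $*$-path with $|f-s|\ge k\ge2$ the sign of $f-s$ is constant, and the $*$-path is contained in a path with $|f-s|\ge k-1$.}
\end{equation}

For $s\in\Z$, the \emph{$s$-clusters} are the components of $\{f\ne s\}$. For $s\in\frac12+\Z$ we use the percolation of \cite{Kar}. An edge is an \emph{$s$-cut} if both its endpoints have heights in $\{s\pm\frac12\}$ and either these heights differ, or a coin of probability $1/\cc$ succeeds. Coins are independent for different edges and levels. Each of the four pairs of heights then has weight one jointly with being a cut, so a cut decouples its endpoints. The $s$-clusters are the components left after deleting the $s$-cuts. In both cases, replacing $f$ by $2s-f$ on one $s$-cluster preserves the weight.

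\begin{lemma}\label{lem:mono}
Consider the model on any finite graph.
\begin{itemize}
\item[(i)] The heights are positively associated (FKG) and increase with the boundary values.
\item[(ii)] Let $s\in\frac12+\Z$, or let $s\in\Z$ and $\cc\ge2$. Restrict $H=|f-s|$ to an interval at each vertex, require some edges to be $s$-cuts, and require the sign of $f-s$ to be constant on each of some given sets where $H>0$. Then $H$, jointly with the set of edges that are not $s$-cuts, is positively associated. It increases when intervals are raised, cuts are dropped, or the given sets are enlarged or merged.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is standard. For (ii) we use Holley's criterion as in \cite[Appendix B]{Kar}. We must show that the weight ratio for raising $H(x)$ by one increases with $H$ and with the sign constraints. If $H(x)\ge1$, this is log-concavity of the edge weight.

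If $H(x)=\frac12$, there is an extra factor, the probability that the signs agree at $x$ and its neighbours. Given $H$, the uncut edges form an FK--Ising configuration in which edges touching $\{H>\frac12\}$ are open. This configuration increases with $H$ and the constraints, and hence so does the factor. The joint statement follows too.

If $H(x)=0$, the ratio is $2^{1-m}\cc^{\,n_1-n_0}$. Here $n_i$ counts the neighbours with $H=i$, and $m$ counts the independent signs among them. Raising a neighbour to $1$ multiplies this by at least $\cc^2/2\ge1$, and the other changes can only lower $m$.
\end{proof}

We call (ii) \emph{absolute monotonicity}, or AM. It applies when the boundary values lie on one side of $s$, and it still applies after conditioning on $H$ outside a region. In particular, $|f|$ under $\sP_D$ increases with $D$ when $\cc\ge2$. We use the spatial Markov property without comment.

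Write $\sP^\xi_D$ for the model with boundary values $\xi$, and $\sP_D^{[s]}$ for the model in which all edges leaving $D$ are $s$-cuts. Comparing the weights at the vertices next to $D^c$ gives the stochastic ordering
\begin{equation}\label{eq:sand}
\sP_D^{[-1/2]}\preceq\sP_D\preceq\sP_D^{[1/2]}.
\end{equation}

\begin{definition}
The parameter $\cc$ is \emph{rough} if there are $K,c>0$ such that, for all large $r$ and all finite $D\supset B_{Kr}$,
\[
\sP_D[\text{a circuit of }\{f\ge1\}\text{ in }B_{Kr}\text{ surrounds }B_r]\ge c .
\]
\end{definition}

We use the following estimate of Karrila, which is the bound $\inf b_n>0$ of \cite[Sections 6.2 and 10.1]{Kar}. \emph{For $1\le\cc\le2$ there are $K,c>0$ such that, for large $r$ and a lozenge $L\subset B_{Kr}$, a $*$-circuit of $\{f\ge2\}$ surrounds $B_r$ with $\sP_L^{[-1/2]}$-probability at least $c$.} By \eqref{eq:face}, AM, sign symmetry and \eqref{eq:sand}, every $\cc\in[1,2]$ is rough.

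\section{Crossings of narrow corridors}

In this section and the next, $\cc\ge2$.

A \emph{symmetric quad} is a Jordan domain $Q$ whose boundary is split into four arcs, alternately \emph{ends} and \emph{sides}, together with a reflection $\theta$ of $\G$ that preserves $Q$ and exchanges ends with sides.

\begin{lemma}\label{lem:neck}
Let $k\ge1$ and let $0\le\xi\le k$ be boundary values for a finite set $X$. Let $Q$ be a symmetric quad and $N$ a union of components of $X\cap Q$. Suppose that every edge from $N$ to $Y=(X\setminus N)\cup\{\xi\neq0\}$ leaves $Q$ through an end. Let $E$ be the event that a path of $\{f\ge k\}$ starts at the boundary and crosses $Q$ from end to end inside $N$. Then $\sP_X^\xi[E]\le\frac12$.
\end{lemma}

\begin{proof}
Build a graph $G$ from $Q$ and disjoint copies of $Y$ and $\theta Y$, joining $Y$ to $N$ and $\theta Y$ to $\theta N$ as in $\G$. End every remaining half-edge of $Q$, $X\setminus N$ and $\theta(X\setminus N)$ at a new boundary vertex. Keep the values $\xi$ in $Y$. Put the value $0$ at their mirror images and at the new boundary vertices. Conditioning on $f=0$ at the free vertices outside $X$ gives back $\sP^\xi_X$. The event $E$ is increasing in $|f|$, so $\sP_X^\xi[E]\le\sP_G[E]$ by AM.

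The boundary values of $k-f\circ\theta$ are at least those of $f$. Hence, with probability at least $\sP_G[E]$, a path of $\{f\le0\}$ joins the sides of $Q$. This event is disjoint from $E$.
\end{proof}

A vertical crossing of a horizontal strip $S$ is drawn as a simple curve, with its first and last vertices just outside $S$. Its \emph{first passage} through a substrip is the piece that ends at its first visit to the top of the substrip and starts at the preceding visit to the bottom. If a crossing lies between two others, then so does its first passage.

A \emph{corridor} is the set $X$ of vertices of $S$ between two disjoint vertical $*$-crossings $\gamma_L,\gamma_R$. Let $R$ be the region between their first passages through a substrip $S'$. We call $X$ \emph{narrow in $S'$} in either of two cases.
\begin{itemize}
\item $R$ is contained in a $60^\circ$ rhombus $Q$ whose ends lie on the two boundary lines of $S'$.
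\item The first passage of $\gamma_L$ reaches a vertical axis lying to the right of the starting point of that of $\gamma_R$, or the mirror statement holds. Then let $Q$ be bounded by this passage stopped at the axis, its mirror image, and the bottom of $S'$. The ends of $Q$ are the mirror image and the left half of the base.
\end{itemize}
In both cases $Q$ is a symmetric quad, $X$ leaves $N=X\cap R\cap Q$ only through the ends, and every vertical crossing of $R$ in $X$ crosses $Q$ inside $N$.

\begin{lemma}\label{lem:corridor}
Let $X$ be narrow in three separated substrips $S_1,S_2,S_3$, with $S_1$ at the bottom of $S$ and $S_3$ at its top. Let $g$ follow the model with nonnegative boundary values in a domain containing $X$. Condition on $|g|$ outside $X$ and on $g\ge2$ along $\gamma_L\cup\gamma_R$. Then, with probability at least $1/8$, no path of $\{g\le1\}$ crosses $X$ vertically.
\end{lemma}

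\begin{proof}
By \eqref{eq:face}, the event says that a $*$-path of $\{|g|\ge2\}$ joins $\gamma_L$ to $\gamma_R$. By AM we may lower the boundary values to $(2-d_\G(\cdot,\gamma_L\cup\gamma_R))_+$. Then $f=2-g$ has boundary values in $[0,2]$, and they vanish on $\gamma_L\cup\gamma_R$.

By Lemma~\ref{lem:neck} with $k=2$ and FKG, with probability at least $1/4$ the components of $\{f\ge2\}$ attached to the boundary cross neither $S_1$ nor $S_3$. Reveal them and their neighbours. The remaining domain contains $X\cap S_2$ and has boundary values in $\{0,1\}$. Now apply Lemma~\ref{lem:neck} with $k=1$ in $S_2$.
\end{proof}

Let $S$ now be a rectangle of height $n$, with bottom, middle and top fifths $S_1,S_2,S_3$. The \emph{shape} of a vertical crossing is the vector in $\R^9$ formed by the initial, smallest and largest abscissae of its three first passages. Shapes are monotone in the left-to-right order. If two disjoint crossings have shapes in a common cube of side $n/1000$, their corridor is narrow in each $S_i$. Indeed, unless the second case above holds, both passages lie in a vertical band of width $n/50$, and the first case holds.

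Call a vertical $*$-crossing \emph{high} if $g\ge2$ on it, and a vertical crossing path \emph{low} if $g\le1$ on it.

\begin{lemma}\label{lem:alt}
Let $g$ have nonnegative boundary values in a domain containing $S$, and fix a cube $\mathcal B$ of side $n/1000$. There are random $*$-crossings $\gamma_L,\gamma_R$, possibly undefined, with these properties.
\begin{itemize}
\item[(i)] Suppose that high crossings $\gamma<\gamma'$ have shapes in $\mathcal B$ and are separated by a low one. Then $\gamma_L,\gamma_R$ are defined, $\gamma_L\le\gamma'$, and $\gamma_R\ge\gamma$.
\item[(ii)] Given $\gamma_L,\gamma_R$, with probability at least $1/32$ both are high and no low crossing runs to the right of $\gamma_L$ and to the left of $\gamma_R$.
\end{itemize}
\end{lemma}

\begin{proof}
Take the leftmost $*$-crossing of $\{|g|\ge2\}$, then the leftmost one strictly to its right, and so on. Let $\gamma_L$ be the first with shape in $\mathcal B$. Define $\gamma_R$ in the same way from the right.

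In (i), by \eqref{eq:face} and duality, a path of $\{|g|\le1\}$ separates $\gamma$ from $\gamma'$. The first member of our sequence to the right of that path lies between $\gamma$ and $\gamma'$, so its shape is in $\mathcal B$. The argument for $\gamma_R$ is symmetric.

For (ii), given $|g|$, both crossings are positive with probability at least $1/4$. If a crossing can pass between them, they bound a corridor and are determined by $|g|$ outside it. Apply Lemma~\ref{lem:corridor}.
\end{proof}

\section{Pushing, renormalization and the phase dichotomy}

For boundary values in $\{0,1\}$, let $\cC$ be the union of the components of $\{f\ge1\}$ attached to the boundary. The constants in the next three statements do not depend on $\cc$.

\begin{lemma}[Pushing]\label{lem:push}
Let $D\subset B_{Kn}$ have boundary values in $\{0,1\}$ that vanish outside a half-plane $H$. With probability at least $c(K)$, the set $\cC$ stays within distance $n$ of $H$.
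\end{lemma}

\begin{proof}
Choose coordinates with $H=\{x_2>2m\}$ and $D\subset\{x_2\ge-2m\}$, where $m\asymp n$. It suffices to show that $\cC$ avoids $\{x_2<-m\}$ with probability at least $c$. Indeed, revealing the $0$-clusters that meet this set then reduces the depth from $4m$ to $3m$, and we can iterate.

By AM we may enlarge $D$ outside $H$ so that it is invariant under the reflection $\tau$ in the horizontal axis and meets $\{|x_2|\le2m\}$ in a rectangle. Then $1-f\circ\tau$ dominates $f$. Put $S=D\cap\{|x_2|\le m\}$ and $g=2-f$. Low crossings have $f\ge1$ and high ones have $f\le0$. Let $\epsilon$ be the probability that $S$ has no low crossing. We need $\epsilon\ge c$.

By the square-root trick, there is a cube $\mathcal B$ such that, with probability at least $1-\epsilon^{c}$, some low crossing has a mirror image with shape in $\mathcal B$. Classify these crossings by the area to their left. If an interval of areas is hit with probability at least $1-\eta$, then by FKG it splits into two closed intervals with a common endpoint, each hit with probability at least $1-\sqrt\eta$. We thus obtain consecutive intervals $I_1,\dots,I_7$, each hit with probability at least $1-\epsilon^{c/8}$.

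By domination, each $I_i$ is hit with at least the same probability by a high path with shape in $\mathcal B$. So with probability at least $1-7\epsilon^{c/8}$ there are seven ordered crossings, alternately high and low, the four high ones having shapes in $\mathcal B$. By Lemma~\ref{lem:alt}, this event has probability at most $31/32$.
\end{proof}

\begin{lemma}\label{lem:islands}
There is $K_0$ with the following property. Let $D\cup\{x,x'\}\subset B_{Kn}$ and $|x-x'|\ge K_0n$. Suppose the boundary values are at most $3$ in $B(x,n)\cup B(x',n)$ and at most $0$ elsewhere. With probability at least $c(K)$, both $\A(x,n)$ and $\A(x',n)$ contain $*$-circuits of $\{f\le0\}$.
\end{lemma}

\begin{proof}
We may assume that the boundary values are nonnegative. At the cost of a factor $1/4$ for the signs, it suffices to find $*$-circuits of $\{|f-3|\ge3\}$. By AM we may condition on $0\le f\le6$ in the two balls, and then regard these heights as boundary values.

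We claim the following. If boundary values in $\{0,1\}$ vanish outside two hexagons of radius at most $2n$ around $x$ and $x'$, then with probability at least $c$ the set $\cC$ stays within $n/12$ of the hexagons. Apply the claim, by monotonicity, to $f-5$, reveal the components of $\{f\ge6\}$ attached to the boundary, and continue downwards. Six such steps prove the lemma.

To prove the claim, take a wedge of opening $30^\circ$ that contains both hexagons and has its apex within $O(n)$ of $x$. By Lemma~\ref{lem:push} and FKG, $\cC$ stays in a slightly larger wedge with probability at least $c$. Reveal the clusters that leave this wedge. By AM we may assume that the remaining domain fills the wedge between distances $Cn$ and $10^4Cn$ from the apex. With one side of the wedge vertical, the wedge is narrow in every strip between heights $r$ and $10r$ above the apex. So for $K_0$ large, Lemma~\ref{lem:corridor} with $g=2-f$ separates the clusters of the two hexagons with probability at least $1/8$.

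Reveal the cluster of the second hexagon, and apply Lemma~\ref{lem:push} to the six sides of the first. This confines the first cluster with probability at least $c$. Symmetry and FKG confine both.
\end{proof}

Let $q_n$ be the $\sP_{B_n}$-probability that $\{f\ne0\}$ contains a path of diameter at least $n/10$.

\begin{proposition}[Renormalization inequality]\label{prop:ren}
There are $K,C$ such that $q_N\le Cq_n^2$ whenever $n$ is large and $Kn\le N\le K^2n$.
\end{proposition}

\begin{proof}
Put $m=n/5$. Reveal the $*$-component of $\{f\le0\}$ containing $B_N^c$, together with the vertices that share a face with it. The latter have heights in $[1,3]$, and they form a connected set in each component of the complement. Hence with probability at least $q_N/2$ we reveal a positive path of diameter at least $N/10$. For some deterministic $x,x'$ with $|x-x'|\ge N/20$, such a path meets both $B(x,m/3)$ and $B(x',m/3)$ with probability at least $cq_N$.

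Apply Lemma~\ref{lem:islands} to $f-3$ in the unrevealed domain. With probability at least $cq_N$, each of $B(x,m)$ and $B(x',m)$ contains a positive path of diameter $m/2$, and no path of $\{f\ge4\}$ crosses $\A(x,m)$ or $\A(x',m)$. This event can be detected by revealing only the two balls and the components of $\{f\ge4\}$ that meet them. That leaves boundary values at most $3$.

A second use of Lemma~\ref{lem:islands} surrounds the two balls by $*$-circuits of $\{f\le0\}$ inside $B(x,n)$ and $B(x',n)$. Given the outermost such circuits, the two positive paths occur independently, each with probability at most $q_n$. Hence $cq_N\le q_n^2$.
\end{proof}

\begin{theorem}\label{thm:dich}
For $\cc\ge2$, either $\cc$ is rough, or there is $a>0$ such that, for all $D$, $x$ and $n$,
\begin{equation}\label{eq:loc}
\sP_D[\text{the $0$-cluster of $x$ leaves }B(x,n)]\le Ce^{-n^a}.
\end{equation}
The second alternative implies \emph{(Loc)} and is an open condition on $\cc$.
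\end{theorem}

\begin{proof}
Suppose that $Cq_n<1$ for one large $n$, with $C$ from Proposition~\ref{prop:ren}. This is an open condition, and iteration gives $q_N\le Ce^{-N^{a}}$. Reveal the clusters that leave $B(x,2^{j-1}n)$, for $j$ decreasing to $1$. By AM, step $j$ reaches $x$ with probability at most $q_{2^jn}$. This gives \eqref{eq:loc}, and (Loc) follows because $f$ is Lipschitz.

Otherwise $q_n\ge c$ for all large $n$. We work in horizontal strips of width $O(n)$ with zero boundary values. By AM, their measures exist and are invariant under horizontal translations.

\emph{An RSW estimate.} Let $j\in\{1,2\}$. Suppose that a rectangle with both sides of order $n$ is crossed vertically by $\{f\ge j\}$ with probability at least $c$. We claim that every rectangle of length $O(n)$ in the same horizontal band has a horizontal $*$-crossing of $\{f\ge j\}$ with probability at least $c'$.

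Put $g=f+2-j$. For some cube of side $10^{-5}$ times the height of the band, a high crossing with shape in that cube has probability $p\ge c$. Let $H_i$ be translates of this event whose starting intervals $I_i$ tile the bottom line. Let $L_i$ be the event that a low crossing of the band starts in $I_i$. If $\PP[L_i^c]\le p^4/3$, then by FKG
\[
\PP[H_1\cap L_2\cap H_3\cap H_5\cap L_6\cap H_7]\ge p^4/3 .
\]
On this event $\gamma_L$ starts to the left of $I_4$ and $\gamma_R$ to its right. Lemma~\ref{lem:alt} then gives $\PP[L_4^c]\ge p^4/96$. So $\PP[L_i^c]\ge p^4/96$ in any case, and FKG and duality prove the claim.

\emph{Circuits.} By rotation symmetry, some $2n\times n/100$ rectangle is crossed vertically by $\{f\ne0\}$ with $\sP_{B_n}$-probability at least $c$. By AM and sign symmetry, the same holds for $\{f\ge1\}$ and all translates of this rectangle well inside a strip. Join these crossings by the horizontal ones given by the claim. With probability at least $c$, this yields a $*$-circuit of $\{f\ge1\}$ around $B_n$ inside $B_{Cn}$.

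Inside the outermost such circuit, $f-1$ dominates the model with zero boundary values. So the rectangle is crossed by $\{f\ge2\}$ with probability at least $c$. Repeat the construction with $j=2$ in a wider strip. By \eqref{eq:face}, we obtain a circuit of $\{f\ge1\}$ around $B_n$ inside $B_{C'n}$, with probability at least $c$.

Finally, apply Lemma~\ref{lem:corridor} with $g=2\pm f$ to consecutive pieces of the strip. A $0$-cluster joins $B_{C'n}$ to $B_{Kn}^c$ with probability at most $Ce^{-cK}$. Fix $K$ large and reveal the clusters that leave $B_{Kn}$. By AM and sign symmetry, $\cc$ is rough.
\end{proof}

\section{Locating the phases}

In this section $D$ is large and its outer boundary lies in $\Lambda$. A \emph{star} is the triple of neighbours of a vertex of $D\setminus\Lambda$. Put $\lambda=\cc^2+\cc$. Summing over the central height gives a star the weight $W$, where, up to shifts and permutations,
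\[
W(0,0,0)=\cc^3+2,\quad W(0,0,\pm1)=\lambda,\quad W(0,1,-1)=\cc,\quad W(0,0,\pm2)=1 .
\]

\begin{proposition}\label{prop:73}
Every $\cc\in[2,7/3]$ is rough.
\end{proposition}

\begin{proof}
Suppose that \eqref{eq:loc} holds instead.

\emph{Step 1: a percolation on stars.} Let each star \emph{link} some of its vertices, by splitting its weight as follows.
\begin{center}
\begin{tabular}{l|l}
heights & outcomes and their weights\\ \hline
$(0,0,0)$ & no link: $\lambda$;\quad all three: the rest\\
$(0,1,-1)$ & no link: $\alpha$;\quad the pair $\{0,1\}$: $\cc-\alpha$\\
$(0,0,1)$ & no link: $\beta$;\quad each of the two pairs $\{0,1\}$: $\gamma$;\quad all three: the rest\\
$(0,1,1)$ & the pair $\{1,1\}$: $1$;\quad all three: the rest\\
$(1,1,-1)$ & the pair $\{1,1\}$: $1$
\end{tabular}
\end{center}
Any other star links all its vertices if their heights are nonnegative, and none otherwise. Let $P(\alpha,\beta,\gamma)$ be the probability that a chain of links joins $0$ to the boundary.

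Condition on a union $\K$ of link clusters of nonnegative vertices, with their heights and internal links. A star with one or two vertices in $\K$ then acts on its other vertices by a weight $w$. We list these weights, with the heights in $\K$ as subscripts. For arguments ranging over $-2,-1,0,1$,
\[
w_{00}=(1,\lambda,\lambda,\beta),\qquad
w_0=\begin{pmatrix}1&\cc&1&0\\ \cc&\lambda&\lambda&\alpha\\ 1&\lambda&\lambda&\beta+\gamma\\ 0&\alpha&\beta+\gamma&1\end{pmatrix}.
\]
For arguments ranging over $-1,0$,
\[
w_{01}^{\rm linked}=(\cc-\alpha,\gamma),\qquad w_{01}^{\rm unlinked}=(\alpha,\beta),\qquad w_{11}=(1,1),\qquad
w_1=\begin{pmatrix}1&\alpha\\ \alpha&\beta\end{pmatrix}.
\]
All other entries vanish. At $(\alpha,\beta,\gamma)=(1,1,\cc-1)$, every $w$ is invariant under $f\mapsto-1-f$. Taking for $\K$ the cluster of the boundary gives
\[
\tfrac12=\sE_D[f(0)+\tfrac12]=\sE_D[f(0)+\tfrac12;\ 0\in\K].
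\]
Since the variance is bounded, $P(1,1,\cc-1)\ge c$ uniformly in $D$.

\emph{Step 2: interpolation.} We show that $P$ does not decrease along the segment from $(1,1,\cc-1)$ to $(\cc/2,\cc/6,\cc/6)$. On this segment $\beta\ge\alpha/3$ and $\gamma\ge(\cc-\alpha)/3$. Hence:
\begin{itemize}
\item[(a)] raising an argument of $w$ from $-2$ to $-1$ does not decrease $w$;
\item[(b)] raising an argument from $-1$ to $0$ multiplies $w$ by at least $1/3$.
\end{itemize}

Fix an ordered star $(x,y,z)$ and delete it. Let $\K$ be the union of the cluster of $0$ and the cluster of the boundary. Consider the configurations in which these two clusters are distinct, one contains $x$ and the other $y$, $f(x)=0$, $f(y)=1$, and $z\notin\K$. Let $A$ and $B$ be the total weights of those with $f(z)=-1$ and $f(z)=0$ respectively, divided by the original partition function. Summing over ordered stars,
\[
-\partial_\alpha P=\sum A,\qquad -\partial_\beta P\ge\sum B,\qquad -\partial_\gamma P\ge\sum B .
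\]
For the last two bounds, note that in the configurations counted by $B$, linking all three vertices connects $0$ to the boundary, whereas linking none of them, or only $\{y,z\}$, does not.

We claim that $B\ge A/9$. Condition on $\K$ as above. Suppose that $j$ of the two remaining stars at $z$ meet $\K$. In their weights $w$, freeze the argument $f(z)$ at $-1$. By (b), this costs a factor at most $3^j$ in $B/A$.

Next, replace every $w$ by the indicator that its arguments lie in $\{-2,-1\}$. By (a) and the log-supermodularity of $W$, the old and new weights satisfy Holley's lattice condition. So this replacement can only lower the ratio of the probabilities of $f(z)=0$ and $f(z)=-1$.

The new measure is symmetric about $-3/2$. By AM, the ratio is at least its value when the other vertices of the $2-j$ free stars at $z$ are cut off from the rest at level $-3/2$. That value is $\rho^{2-j}$, where
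\[
\rho=\frac{\sum_{u,v\in\{-2,-1\}}W(0,u,v)}{\sum_{u,v\in\{-2,-1\}}W(-1,u,v)}
=\frac{\cc^2+3\cc+1}{\cc^3+3\cc^2+3\cc+2}\ge\frac13,
\]
because $\cc^3\le6\cc+1$. This proves the claim.

Along the segment, $\alpha$ grows by $\cc/2-1$, while $\beta$ and $\gamma$ decrease by $2\cc/3$ in total. Since $\frac19\cdot\frac{2\cc}3\ge\frac\cc2-1$ for $\cc\le7/3$, we get $P(\cc/2,\cc/6,\cc/6)\ge c$.

\emph{Step 3: non-coexistence.} We conclude as in \cite{Lam1}. By AM and \eqref{eq:loc}, $\sP_D$ converges to a Gibbs measure $\nu$ that is positively associated and invariant under lattice symmetries and $f\mapsto-f$. It is also mixing. Indeed, for decreasing local events $E,F$ of $|f|$, with $F$ located outside $B_r$, AM gives $\nu[E]\nu[F]\le\nu[E\cap F]\le\sP_{B_r}[E]\nu[F]$, and the signs of the finite clusters are independent.

Give each star a fair coin, and define a bond percolation $\eta$ on $\G$ as follows. Open the three edges of a star with nonnegative heights that are not all zero. Do the same for $(0,0,0)$ if the coin shows heads. Open the two edges to the nonnegative vertices for $(1,1,-1)$, and for $(0,1,-1)$ if the coin shows heads.

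Then $\eta$ is increasing in $f$ and the coins, hence positively associated. Since $\cc^3+2\le2\lambda$, it dominates the links with parameters $(\cc/2,\cc/6,\cc/6)$. So $\eta$ percolates under $\nu$. The percolation built from $-f$ and the opposite coins has the same law, and it uses no star used by $\eta$. Its infinite paths consist of $\eta$-closed edges, and consecutive edges share a face. So the dual of $\eta$ percolates too.

Almost surely $|f(x)|=o(|x|)$. Replacing $f$ by $\max(f,R-d_\G(0,\cdot))$ is therefore a finite modification, which increases $\eta$ and opens a given ball. A ball can be closed in the same way. The Burton--Keane argument \cite{BK} shows that both infinite clusters are unique. But an invariant, positively associated planar percolation cannot almost surely have a unique infinite cluster and a unique infinite dual cluster \cite[Chapter 9]{She}.
\end{proof}

\begin{proposition}\label{prop:367}
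No $\cc\ge3.67$ is rough.
\end{proposition}

\begin{proof}
Let $E_r$ be the event that a $(-\frac12)$-cluster joins $B_r$ to the boundary. By AM, its probability decreases if we condition on $f\in\{-1,0\}$ on $\Lambda$. The conditioned heights form a triangular-lattice Ising model with plus boundary values and $e^{4\beta}=(\cc^3+2)/\lambda>3$. This is supercritical, since $e^{4\beta_c}=3$ \cite{BD}. So the magnetization of $B_r$ is positive with probability tending to one as $r\to\infty$, uniformly in $D$. On $E_r^c$ it is symmetrically distributed. Hence $\sP_D[E_r]\to1$.

A circuit of $\{f\le-1\}$ around $B_r$ excludes $E_r$. By sign symmetry, $\cc$ is not rough.
\end{proof}

\part{The Gaussian free field in the rough phase}

\section{The infinite-volume field}

This section applies to every $\cc\ge1$. View $\G$ as a brick wall in $\Z^2$, with the redundant constraint $|\nabla f|\le3$ on the missing edges. Sheffield \cite[Chapters 6, 8, 9]{She} proved that the surface tension is strictly convex, and that each interior slope has a unique ergodic gradient Gibbs measure, which is extremal and minimizes the specific free energy at that slope. Let $\mu$ be the one of slope zero. It is mixing, and it is the unique invariant minimizer of the free energy. So it is invariant under lattice symmetries and $f\mapsto-f$, and it is the local limit of the gradient measures on growing tori and on infinite cylinders of growing circumference.

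The \emph{mirrors} are the lines $x\cdot n\in\frac12\Z$, for the six unit vectors $n\in\Lambda$. They are symmetry axes, and no edge crosses them. On a cylinder, the heights on consecutive parallel mirrors form a Markov chain. Given the heights on one mirror, the two sides are independent and have reflected laws. This gives \emph{reflection positivity}: $\mu[X\,\theta X]\ge0$ for local gradient functions $X$ on one side, where $\theta$ is the reflection.

\subsection{The two-point function}

For $x\in\Lambda$ let $\Gamma(x)=\mu[(f(x)-f(0))^2]$. By the ergodic theorem $\Gamma(x)=o(|x|^2)$. Hence
\[
\Gamma(x)=2\int_{\R^2/\Lambda^*}(1-\cos k\cdot x)\,S(dk)
\]
for a positive measure $S$ on the punctured dual torus. We lift $S$ to $\R^2\setminus\Lambda^*$. It has all the symmetries of $\Lambda$.

\begin{proposition}\label{prop:spec}
We have $S(dk)=\psi(k)\,dk/4\pi^2$, with $\psi$ continuous off $\Lambda^*$, and $|k|^2\psi(k)\to\sigma^2$ as $k\to0$, for some $\sigma\ge0$. Consequently $\Gamma(x)=(\sigma^2/\pi+o(1))\log|x|$.
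\end{proposition}

\begin{proof}
Let $\mathcal M$ be the cone of functions on $(0,\pi)$ of the form
\[
F(q)=\int_{[-1,1]}\frac{\rho(du)}{1+u^2-2u\cos q},\qquad \rho\ge0\text{ finite}.
\]
The denominator lies in $[\sin^2q,4]$. So $|F'|\le2F/\sin q$, the cone is closed under vague convergence, and such convergence is locally $C^1$. Moreover, if $F\neq0$ then $1/F$ is concave in $1-\cos q$, being a weighted harmonic mean of positive affine functions.

\emph{Step 1: representation.} Take $n=(1,0)$ and write $k=(2q,p)$. We claim that $\int\chi(p)S(dq,dp)$ has a density in $\mathcal M$, for every smooth compactly supported $\chi\ge0$.

By reflection positivity, $\Gamma(x-\theta y)$ is conditionally negative definite on $\{x_1\ge0\}$. By Schoenberg's theorem, $K=e^{-\epsilon\Gamma}$ is the Fourier transform of a measure $S_\epsilon\ge0$, and $K(x-\theta y)\hat\chi(x_2-y_2)$ is a positive semidefinite kernel on the half-plane. Test it on functions that are constant on long stretches of the columns $x_1=j/2$. This shows that the bounded sequence $M_j=\sum_{x_1=j/2}K(x)\hat\chi(x_2)$ has a positive semidefinite Hankel matrix $(M_{j+l})_{j,l\geq 0}$. So $M_j=\int_{[-1,1]}u^{|j|}\,\nu(du)$ for some $\nu\ge0$.

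By Poisson summation, the $M_j$ are proportional to the Fourier coefficients of $\int\chi(p)S_\epsilon(dq,dp)$. On $(0,\pi)$ this measure is thus a mixture of Poisson kernels, and it lies in $\mathcal M$. Since $S_\epsilon/\epsilon\to2S$ vaguely off $\Lambda^*$, the claim follows.

\emph{Step 2: regularity.} For each $n$ we get $|\partial_nS|\le CS/|\sin(k\cdot n/2)|$ in the sense of distributions, where the sine does not vanish. If $k\notin\Lambda^*$, the sine is nonzero for two independent directions $n$. By mollification and Gronwall's lemma, $S$ has a locally Lipschitz density, and
\begin{equation}\label{eq:harnack}
|\nabla\psi(k)|\le C\psi(k)/|k|\quad\text{near }0 .
\end{equation}
It follows that $\psi(2\,\cdot,p)\in\mathcal M$ for every $p$. By the convergence property of $\mathcal M$, $\psi$ is $C^1$.

\emph{Step 3: rigidity.} For $p=0$, dominated convergence in the representation gives
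\[
t^2\psi(tn)\to4\rho(\{1\})=:\sigma^2,\qquad t^3\partial_t\psi(tn)\to-2\sigma^2\qquad(t\to0).
\]
If $\sigma=0$, we conclude by \eqref{eq:harnack}. Otherwise \eqref{eq:harnack} makes the functions $1/(\epsilon^2\psi(\epsilon k))$ precompact on $\R^2\setminus\{0\}$. Let $R$ be a limit point, and fix $p>0$. The function
\[
J(t)=(t^2+p^2)/\sigma^2-R(t,p)
\]
is convex in $t^2$. At $t_0=p/\sqrt3$, the point $(t_0,p)$ lies on the axis of another unit vector of $\Lambda$. There $\nabla\psi$ is radial by symmetry, so both $\psi$ and $\nabla\psi$ are asymptotic to those of $\sigma^2/|k|^2$. Passing to the limit in the tangent inequality for the concave function $1/F$ gives $J(t_0)=0$ and $J\ge0$.

By \eqref{eq:harnack}, $J(t)=o(t^2)$ as $t\to\infty$. Convexity forces $J=0$ on $[t_0,\infty)$. So $R=|k|^2/\sigma^2$ on a $60^\circ$ sector, and hence everywhere.
\end{proof}

\subsection{Gaussian fluctuations}

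\begin{proposition}\label{prop:clt}
Let $g\in C_c^\infty(\R^2)$ with $\int g=0$. Under $\mu$, $f_\delta(g)$ converges in law to a centred Gaussian variable with variance $\sigma^2\langle g,(-\Delta)^{-1}g\rangle$.
\end{proposition}

\begin{proof}
Put $b=\sqrt3$, $e=(1,0)$ and $\Lambda_0=\Z\times b\Z$, and fix $f(0)=0$. By the ergodic theorem we may replace $f_\delta(g)$ by $X=b\delta^2\sum_{\Lambda_0}g(\delta x)f(x)$. On $\Lambda_0$, the spectral density is $\bar\psi(k)=\psi(k)+\psi(k+2\pi e)$ on $[-\pi,\pi]\times[-\pi/b,\pi/b]$.

We work on a cylinder so wide that the gradients in $B_{\delta^{-2}}$ have a law within $e^{-1/\delta}$ of $\mu$ in total variation, and we omit the resulting errors. Let $\F_t$ be generated by the gradients in $\{x_1\le t\}$. Given $\F_t$, the heights are positively associated. By the Markov property and reflection, for $m\in\mathbb N$ and $x\in\Lambda_0$ with $x_1\ge0$,
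\begin{align*}
0\le\kappa(x)&:=\E\Cov(f(x),f(me)\mid\F_0)=\tfrac12\big(\Gamma(x+me)-\Gamma(x-me)\big)\\
&=\frac1{2\pi^2}\int\sin(k\cdot x)\sin(mk_1)\bar\psi(k)\,dk .
\end{align*}
The numbers $\kappa(m,y)$, $y\in b\Z$, are nonnegative Fourier coefficients of a continuous function of $k_2$. So they are summable, and
\[
\sigma_m^2:=\frac bm\sum_y\kappa(m,y)=\frac1{\pi m}\int_{-\pi}^\pi\sin^2(mt)\bar\psi(t,0)\,dt\ \longrightarrow\ \sigma^2\qquad(m\to\infty).
\]

\emph{Step 1: martingale approximation.} Let
\[
a(z)=\frac1\pi\int_{x_1>z_1}g(x)\frac{x_1-z_1}{|x-z|^2}\,dx .
\]
Then $|\hat a|=|\hat g|/|k|$, so $\Var X\to\sigma^2\|a\|_2^2$, which is the asserted variance. For $\tilde a\in C_c^\infty$, put $\xi_z=f(z+me)-f(z)$ and
\[
\Delta_j=b\delta\sum_{z\in\Lambda_0:\,z_1=jm}\tilde a(\delta z)\big(\xi_z-\E[\xi_z\mid\F_{jm}]\big),\qquad N=\sum_j\Delta_j .
\]
These are martingale differences, and $\Var N\to\sigma_m^2\|\tilde a\|_2^2$. Also, locally uniformly in $\delta z$,
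\[
b\delta\sum_{x_1>z_1}g(\delta x)\kappa(x-z)=m\sigma^2a(\delta z)+o(1).
\]
To see this, rescale $k$ by $\delta$ in the formula for $\kappa$. The multiplier converges to a multiple of $mk_1/|k|^2$ and is $O(m/|k|)$. The Fourier sum of the truncated test function is $O((1+|k_1|)^{-1}(1+|k_2|)^{-2})$. So dominated convergence applies. It follows that $\Cov(X,N)\to\sigma^2\langle a,\tilde a\rangle$, and
\begin{equation}\label{eq:approx}
\E(X-N)^2\longrightarrow\sigma^2\|a-\tilde a\|_2^2+(\sigma_m^2-\sigma^2)\|\tilde a\|_2^2 .
\end{equation}

\emph{Step 2: the martingale is nearly Gaussian.} Split each column into blocks $I$ of $R$ consecutive points, and put $\Xi_I=b\delta\sum_{z\in I}\tilde a(\delta z)\xi_z=O(\delta)$. Below, conditional moments of $\Xi_I$ refer to the $\sigma$-algebra $\F$ of its column. We let $\delta\to0$, then $R\to\infty$, then $m\to\infty$.

For associated variables $Y_i$ and smooth real functions $F,G$, Newman's inequality \cite{New} states that
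\[
|\Cov(F(Y),G(Y))|\le\sum_{i,l}\|\partial_iF\|_\infty\|\partial_lG\|_\infty\Cov(Y_i,Y_l).
\]
Use it conditionally, to factor the characteristic function of $\Delta_j$ over blocks. Since $\kappa(m,\cdot)$ is summable, the total error tends to zero in $L^1$. Taylor's formula then gives
\[
\prod_j\E[e^{i\Delta_j}\mid\F_{jm}]-e^{-V/2}\to0,\qquad V=\sum_I\Var(\Xi_I\mid\F),\qquad \E V\to\sigma^2\|\tilde a\|_2^2 .
\]
Now $V\le V'=\sum_I\E[\Xi_I^2\mid\F]$. The difference $V'-\sum_I\Xi_I^2$ is a sum of $O(1/\delta)$ martingale differences of size $O(\delta)$, so it tends to zero. By the ergodic theorem and then Fej\'er's theorem, the first two limits take $\sum_I\Xi_I^2$ in $L^1$ to
\[
\frac{2\|\tilde a\|_2^2}{\pi m}\int_{-\pi}^\pi\sin^2(mt/2)\bar\psi(t,0)\,dt ,
\]
which tends to $\sigma^2\|\tilde a\|_2^2$. So $\E(V'-V)\to0$, and $V\to\sigma^2\|\tilde a\|_2^2$ in $L^1$.

The product of conditional characteristic functions thus tends in probability to $\zeta=e^{-\sigma^2\|\tilde a\|_2^2/2}$. Divide the exponential of the partial sums by the partial products, and stop just before the latter fall below $\zeta/2$ in modulus. This is a bounded martingale of mean one, so $\E e^{iN}\to\zeta$. Finally let $\tilde a\to a$ in \eqref{eq:approx}.
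\end{proof}

\section{Estimates for pinned measures}

From now on $\cc$ is rough.

\begin{lemma}\label{lem:circ}
Let $s\in\frac12+\Z$, and suppose the boundary condition consists of $s$-cuts and of heights on one side of $s$, all outside $\A(x,r)$. Given $|f-s|$ outside $\A(x,r)$, this annulus contains a circuit of $\{|f-s|\ge k\}$ with probability at least $c(k)$, once $r$ is large. With probability at least $c(k)/2$, the circuit is on the same side of $s$ as the boundary heights.
\end{lemma}

\begin{proof}
Iterate the definition of roughness inside outermost circuits. Under $\sP_{B_{K^j\rho}}$, a circuit of $\{f\ge j\}$ surrounds $B_\rho$ with probability at least $c^j$. Take $j=k+2$ and $\rho=K^{-j}r/4$, and cover the middle circle of the annulus by boundedly many balls of radius $\rho$. By \eqref{eq:sand} and AM, with probability at least $c(k)$ all these balls are surrounded by circuits of $\{|f-s|\ge k+1\}$. These circuits block every $*$-crossing of the complementary set.
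\end{proof}

Let $\tilde\mu$ be the infinite measure on height functions obtained from $\mu$ by summing over the additive constant. It is reflection positive for the same reason as $\mu$. For $s\in\frac12+\Z$, an \emph{$s$-pinning} is a possible event $A$ requiring that finitely many given edges are $s$-cuts and finitely many given vertices have given heights above $s$. Let $V(A)\neq\emptyset$ be the set of vertices involved, and put
\[
\cZ(A)=\tilde\mu[A],\qquad \PP_A=\tilde\mu[\,\cdot\mid A].
\]
Here $\cZ(A)>0$, because $f$ grows sublinearly and so any finite pattern can be inserted. The measure $\PP_A$ is a local reweighting of $\mu$, and hence a limit of pinned measures on tori. Whenever infinite clusters might occur, we argue on tori and pass to the limit. Constants may depend on a bound $M$ for $|f|$ on $V(A)$. Set $v(r)=\sE^{[s]}_{B_r}(f(0)-s)^2$.

\subsection{Moments}

\begin{lemma}\label{lem:tight}
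Suppose that $V(A)$ contains a connected set of diameter at least $r'$ within distance $R\ge\max(r,r')$ of $x$. Put $\ell=\log(2R/\min(r,r'))$. Then:
\begin{itemize}
\item[(a)] $\A(x,r)$ contains a circuit of $\{|f|\le k\}$ with probability at least $1-C\ell/k$;
\item[(b)] the conditional mean $m_x$ of $f(x)$ given the exterior of $B(x,2r)$ satisfies $\|m_x\|_p\le C_p\ell$;
\item[(c)] $\|f(x)\|_2\le\sqrt{v(2r)}+C\ell$.
\end{itemize}
\end{lemma}

\begin{proof}
We adapt \cite[Section 10.4]{Kar}. First suppose that $A$ consists of $s$-cuts only and that $V(A)$ crosses an annulus. Put $h=f-s$. We claim that with probability at least $c$ the annulus contains a circuit with $|h-3|\ge3/2$. Such a circuit meets $V(A)$, so $h\le3/2$ on it.

By AM about $s+3$, we may condition on $0<h<6$ at the vertices adjacent to the annulus. It then suffices to find a circuit with $|h|\le3/2$. By AM about $s$, we may drop the cuts and take the constant boundary value $h=11/2$. Lemma~\ref{lem:circ} now gives a circuit with $h<0$, with probability at least $c$. By \eqref{eq:face} it blocks all $*$-crossings of $\{|h|\ge5/2\}$, and the claim follows by duality.

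In general, for a half-integer $t>M+1$, let $\cC_t$ be the union of the $t$-clusters meeting $V(A)$. Given $\cC_t$, the other heights behave as if all edges touching $\cC_t$ were $t$-cuts. So if $\cC_t$ crosses an annulus, then $\cC_{t+3}$ contains a circuit in it with conditional probability at least $c$.

A circuit in $\A(y,\rho)$ crosses $\A(y',\rho')$ whenever $|y-y'|=3\rho/2$ and $0.6\le\rho'/\rho\le1.2$. A chain of $O(\ell)$ such annuli leads from the given connected set to $\A(x,r)$. Raise $t$ in steps of three, and let $T$ be the first level at which $\cC_T$ contains a circuit in $\A(x,r)$. Then $\|T\|_p\le C_p\ell$.

Given this exploration, either $x\in\cC_T$ and $f(x)<T$, or $x$ lies in a domain $U\subset B(x,2r)$ carrying the law $\sP_U^{[T]}$. So the conditional mean of $f(x)$ is at most $T$, and $\E(f(x)-T)_+^2\le v(2r)/2$. The same argument applies to $-f$. Together with \eqref{eq:face}, this gives all three statements.
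\end{proof}

By the Lipschitz property, (b) extends to bounded $r$ and $r'$. In particular, it covers a single pinned vertex, with $r'=1$.

\subsection{Separating circuits}

\begin{lemma}\label{lem:zero}
Let $A$ be an $s$-pinning. Suppose that $V(A)$ contains a connected set of diameter at least $r$ within distance $Kr$ of $x$, and that no height is prescribed in $B(x,16r)\setminus B(x,r)$. Let $O$ be the event that no $s$-cluster crosses this annulus. For every $\epsilon>0$ there is $\kappa=\kappa(\epsilon,K,M)>0$ such that, for large $r$,
\[
\PP_A[F\cap O]\ge\kappa(\PP_A[F]-\epsilon)
\]
for all events $F$ determined by $|f-s|$ and the $s$-cuts in $B(x,r)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:tight}(a), for some half-integer $k$, both $\A(x,r)$ and $\A(x,8r)$ contain circuits of $\{|f-s|\le k\}$ with probability at least $1-\epsilon$. Condition on the innermost one in the first annulus and the outermost one in the second, and on $|f-s|$ and the cuts off the region between them. By AM we may drop the required cuts in this region and take the constant boundary value $s+k$. By Lemma~\ref{lem:circ}, a circuit of $\{f<s\}$ then separates the two boundaries with probability at least $\kappa$.
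\end{proof}

Suppose that $V(A)$ crosses $B(x,16^jr)\setminus B(x,r)$ and that no height is prescribed there. Let $p_i$ be the probability that an $s$-cluster joins $B(x,r)$ to distance $16^ir$. Then $p_{i+1}\le p_i-\kappa(p_i-\epsilon)$ for $i<j$. So, uniformly for large $r$,
\begin{equation}\label{eq:arm}
p_j\to0\qquad(j\to\infty).
\end{equation}

\begin{lemma}\label{lem:renew}
For $K\ge2$ there is an event of $\mu$-probability at least $1-CK^{-c}$, given which the gradients outside $B_{Kr}$ follow a mixture of measures $\PP_A$. Each $A$ consists of cuts only, and $V(A)\subset B_{Kr}$ is connected with diameter at least $r$.
\end{lemma}

\begin{proof}
Fix $f(0)=0$, $U_0=\{0\}$, $s_0=-\frac12$, and a large integer $k$. Let $U_{i+1}$ be the set reachable from $U_i$ without crossing an $(s_i\pm k)$-cut, with its holes filled. The edges leaving it are cuts of one common level $s_{i+1}$, since consecutive ones share a face. So the exterior has a law of the stated kind.

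Let $\rho_i$ be one plus the radius of $U_i$. Given the past, Lemma~\ref{lem:circ} in successive annuli shows that $\rho_{i+1}>2^j\rho_i$ has probability at most $Ce^{-cj}$. For $k$ large, Lemma~\ref{lem:tight}(a) in a bounded chain of annuli shows that $\rho_{i+1}\ge2\rho_i$ has probability at least $1/2$. Hence $(\rho_i)$ visits each dyadic interval at most twice on average. Stop when it first exceeds $r+1$. The probability that it then exceeds $Kr$ is at most $C\sum_{j\geq0}e^{-c(j+\log K)}$.
\end{proof}

From here until the end of Section~\ref{sec:conv} we measure lengths on $\delta\G$. A \emph{macroscopic pinning} is a family of $(-\frac12)$-pinnings indexed by $\delta$, with all prescribed heights equal to $0$, such that $V(A)$ stays bounded and contains a connected set of diameter at least $c$. Use Lemma~\ref{lem:tight}(b) in disjoint balls, and then H\"older's inequality. For points in a bounded region this gives
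\begin{equation}\label{eq:mom}
\Big|\E_A\prod_{i=1}^pf_\delta(x_i)\Big|\le C\log^p\frac C{\min_{i\ne j}|x_i-x_j|},
\qquad\text{and hence}\qquad\|f_\delta(g)\|_p\le C\|g\|_{L^2}.
\end{equation}

\begin{lemma}\label{lem:mix}
Let $A,A'$ be macroscopic pinnings on one side of a mirror, and let $B$ be one on the other side, at positive distance from the mirror. Then $\PP_A[B]\le C\PP_{A'}[B]$ and $\PP_A[B]\le C\cZ(B)$.
\end{lemma}

\begin{proof}
Take strictly nested rectangles $V(B)\subset Q_1\subset Q_2\subset Q_3$ on the side of $B$. Let $O$ be the event that the union $U$ of the $(-\frac12)$-clusters meeting $Q_1$ stays in $Q_2$. Lemma~\ref{lem:zero} in small annuli and positive association give $\PP_{A\cap B}[O]\ge c$. Let $C_U$ be the event that all edges leaving $U$ are cuts. Then
\[
c\,\PP_A[B]\le\PP_A[B\cap O]=\sum_Uw(U)\,\PP_A[C_U],
\]
where $w(U)$ does not depend on $A$. By AM, $\PP_A[C_U]\le\sP^{[-1/2]}_{Q_3}[C_U]$.

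Under $\PP_{A'}$, the clusters that leave $Q_3$ stay away from $Q_2$ with probability at least $c$. Revealing them and using AM gives $\PP_{A'}[C_U]\ge c\,\sP^{[-1/2]}_{Q_3}[C_U]$. This proves the first bound. The second follows from it and Lemma~\ref{lem:renew}, applied in a ball on the side of $A$.
\end{proof}

\subsection{An arm estimate at the boundary}

Fix $\Omega$ as in Theorem~\ref{thm:main}, and let $D$ be its set of vertices. The next lemma does not use AM about integer levels, so it covers small $\cc$ too.

\begin{lemma}\label{lem:site}
Let $z\in\partial\Omega$, and let the boundary values lie in $\{0,1\}$ and vanish in $B(z,R)\setminus B(z,\rho)$. The probability that a path of $\{f\ge1\}$ crosses this annulus tends to zero as $\delta\to0$ and then $\rho\to0$, uniformly in $z$.
\end{lemma}

\begin{proof}
We repeat the argument for \eqref{eq:arm} at small scales $r$, where $\partial\Omega$ is nearly straight. It suffices to consider the region between circuits in $\A(z,r)$ and $\A(z,8r)$, with boundary values at most $k$ on the circuits and $0$ on $D^c$. We must show that $\A(z,3r)$ contains a circuit of $\{f\le0\}$ with probability at least $c(k)$. By monotonicity we may assume that the boundary values are nonnegative.

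Let $w$ be one of the two points of $\partial\Omega$ at distance $9r/2$ from $z$. Let $x$ lie at distance $\eta r$ from $w$ along the inner normal. Let $E_w$ be the event that a path of $\{f\le0\}$ in $B(w,r)$ joins $D^c$ to $B(x,\eta r/3)$. We claim that $\PP[E_w]\ge c(k)$ for a suitable $\eta=\eta(k)$.

The event $E_w$ is increasing in $|f-k-\frac12|$. So we may condition on $0\le f\le2k+1$ around $B(w,r)$. By monotonicity we may then work in $D'=D\cap B(w,r)$ with boundary values $\zeta=\min(2k+1,d_\G(\cdot,D^c))$. Let $m_x$ be the conditional mean of $f(x)$ given the exterior of $B(x,\eta r/4)$.

This measure is dominated by the following $\frac12$-pinning. Prescribe $\zeta+1$, except in $D^c\cap B(w,r/2)$, where we only require the edges to be cuts. Under that pinning, reflect the $\frac12$-cluster of $x$ whenever no cluster crosses $B(w,r/2)\setminus B(w,2\eta r)$. This bounds the mean of $f(x)-\frac12$ by $\|m_x-\frac12\|_2$ times the square root of the crossing probability. By Lemma~\ref{lem:tight}(b) and \eqref{eq:arm}, we can fix $\eta$ so that $\sE^\zeta_{D'}f(x)\le3/4$.

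On $E_w^c$, revealing the components of $\{f\le0\}$ attached to $D^c$ leaves boundary values at least $1$ around $x$. Hence
\[
\tfrac14\le\sE^\zeta_{D'}[1-f(x);E_w]\le\|1-m_x\|_2\,\sP^\zeta_{D'}[E_w]^{1/2},
\]
and Lemma~\ref{lem:tight}(b) proves the claim.

By Lemma~\ref{lem:circ} and FKG, with probability at least $c(k)$ a chain of circuits of $\{f\le0\}$ in $\Omega\cap\A(z,3r)$ surrounds and joins the two balls $B(x,\eta r/3)$. Intersect this with both events $E_w$, and close the circuit through $D^c$.
\end{proof}

\section{Proofs of the main results}

\subsection{Moving the boundary}

\begin{lemma}\label{lem:move}
Let $A,B$ be macroscopic pinnings, and let $X,Y$ be polynomials in averages $f_\delta(g)$. Suppose that a mirror separates $(A,X)$ from $(B,Y)$, at positive distance from both. Let $\tau_t$ be the translation by $\delta\lfloor t/\delta\rfloor n$, where $n$ is the unit normal pointing towards $B$. If $\E_{A\cap\tau_tB}[X\,\tau_tY]\to0$ as $\delta\to0$ for all large $t$, then $\E_{A\cap B}[XY]\to0$.
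\end{lemma}

\begin{proof}
First move $(B,Y)$ slightly towards the mirror, so that the conclusion concerns some $t_0>0$. By reflection positivity in this mirror and the next, translation by $\delta n$ is a positive contraction for the inner product $\tilde\mu[\theta F\cdot F']$. Put $\mathcal N^2=\cZ(A\cap\theta A)\cZ(B\cap\theta B)$. The spectral theorem gives
\[
\mathcal N^{-1}\cZ(A\cap\tau_tB)\,\E_{A\cap\tau_tB}[X\,\tau_tY]=\int_{[0,1]}u^{t/\delta}\,\nu_\delta(du),\qquad t\in\delta\mathbb N .
\]
By \eqref{eq:mom}, the signed measures $\nu_\delta$ have bounded total variation. So the right side extends to uniformly bounded analytic functions on $\operatorname{Re}t>0$.

By Cauchy--Schwarz, $\cZ(A\cap\tau_tB)\le\mathcal N$. Hence these functions tend to zero for all large real $t$, and by Vitali's theorem they do so locally uniformly. It remains to show that $\cZ(A\cap\tau_{t_0}B)\ge c\mathcal N$. This follows by multiplying the two bounds
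\[
\PP_{\tau_{t_0}^{-1}A}[B]\ge c\,\PP_{\theta B}[B],\qquad \PP_{\tau_{t_0}B}[A]\ge c\,\PP_{\theta A}[A]
\]
given by Lemma~\ref{lem:mix}.
\end{proof}

For a smooth function $G$ of finitely many averages, let $\partial_uG$ be its derivative in the direction $u$, and put
\[
\mathcal D_uG=f_\delta(-\Delta u)\,G-\sigma^2\partial_uG .
\]

\begin{proposition}\label{prop:ibp}
For $u,g_1,\dots,g_p\in C_c^\infty(\Omega)$ and $G=\prod_if_\delta(g_i)$, we have $\sE_D[\mathcal D_uG]\to0$.
\end{proposition}

\begin{proof}
Let $n_1,\dots,n_5$ be the unit vectors at angles $0^\circ,60^\circ,\dots,240^\circ$. For $z\in\Omega$, put $H_j=\{(x-z)\cdot n_j>r\}$. Choose $r>0$ so that the pentagon $P=(\bigcup H_j)^c$ lies in $\Omega$ and the five lines $\partial H_j$ meet $\partial\Omega$ transversally, at finitely many points $z_i$.

By a partition of unity, we may assume that $u$ is supported in the interior of $P$. By multilinearity and \eqref{eq:mom}, we may assume that each $g_i$ is supported in the interior of one cell cut out by the five lines. Then $\mathcal D_uG=ZF$. Here $Z=\mathcal D_uG_0$, the product $G_0$ contains the factors supported in $P$, and $F$ contains the others.

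Take $\rho'\ll\rho\ll1$, and call the part of $\Omega^c$ within $\rho'$ of $\Omega$ the collar. We define three macroscopic pinnings.
\begin{itemize}
\item In $A^0$, all collar edges are cuts and all collar heights are $0$. This induces $\sP_D$.
\item $A^1$ is obtained from $A^0$ by dropping the prescribed heights in the balls $B(z_i,\rho)$.
\item $A^2$ is obtained from $A^1$ by dropping all requirements within $\rho'$ of the five lines.
\end{itemize}
The bound \eqref{eq:mom} holds for all three, uniformly in $\rho$ and $\rho'$.

\emph{Step 1: $\E_{A^2}[ZF]\to0$.} For $j=1,\dots,4$ in turn, translate all pins and factors of $F$ that lie in $H_j$ far in the direction $n_j$. Since $n_j\cdot n_{j+1}>0$, they end up deep in $H_{j+1}$. At each step both sides contain pins, because $(H_1\cup\dots\cup H_4)^c$ is unbounded and so meets the collar. After four steps, all pins and $F$ lie in $H_5$. By Lemma~\ref{lem:move}, it suffices to treat the case where a mirror separates $Z$ from $F$ and the pinning $A$.

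Take $g_0$ of integral one, supported inside $P$. Multiply $G_0$ by a wide smooth compactly supported cutoff in its variables and in $f_\delta(g_0)$ and $f_\delta(\Delta u)$. By \eqref{eq:mom}, this changes $\E_A[ZF]$ by an arbitrarily small amount. Let $Z_t$ be the resulting $Z$ evaluated at $f+t$. By reflection positivity, \eqref{eq:mom} and Lemma~\ref{lem:mix},
\[
\E_A[Z_tF]^2\le C\,\frac{\cZ(A\cap\theta A)}{\cZ(A)^2}\,\tilde\mu[Z_t\,\theta Z_t]\le C\tilde\mu[Z_t\,\theta Z_t].
\]
Integrating over $t\in[0,1]$ turns the right side into $C\mu[\int_\R Z_t\,\theta Z_t\,dt]$. The inner integral is a bounded continuous function of finitely many averages with zero total mass. By Proposition~\ref{prop:clt}, its mean converges to the value for $\sigma$ times the full-plane GFF.

Normalize that field so that its average against $\theta g_0$ vanishes. Its average against $-\Delta u$ then has covariance $\sigma^2\langle u,g\rangle$ with its average against any $g$, and $\partial_u(\theta Z_t)=0$. So Gaussian integration by parts shows that the limit is zero. Since $t\mapsto\E_A[Z_tF]$ is equicontinuous, $\E_A[Z_0F]\to0$.

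\emph{Step 2: from $A^2$ to $A^1$.} Put $h=f+\frac12$. Averaging over cluster signs turns $\prod_lh(x_l)$ into $\prod_l|h(x_l)|$ times the indicator that each cluster without prescribed heights contains an even number of the $x_l$. This is increasing in $|h|$ and the uncut edges. So for a product $\Pi$ of averages of $h$ against nonnegative test functions, AM gives $\E_{A^1}\Pi\le\E_{A^2}\Pi$.

Under $A^2$, reveal the clusters that meet the gaps in the collar. Let $O$ be the event that they stay in the balls $B(z_i,\rho/2)$. On $O$, the remaining field has more required cuts than under $A^1$. Hence
\[
\E_{A^2}\Pi\le\E_{A^1}\Pi+C\,\PP_{A^2}[O^c]^{1/2}.
\]
By \eqref{eq:arm}, the error vanishes as $\delta\to0$ and then $\rho'\to0$. So $\E_{A^1}[ZF]\to0$.

\emph{Step 3: from $A^1$ to $A^0$.} Let $\xi$ equal $1$ in the balls $B(z_i,\rho)$ and $0$ elsewhere. Under $A^1$, the boundary values of $D$ lie between $-\xi$ and $0$. In a monotone coupling with $\sP_D$, the two averages against $g$ differ in $L^1$ by at most $\sE^\xi_Df_\delta(|g|)$. The conditional mean of this last average is zero unless a path of $\{f\ge1\}$ joins one of the balls to the support of $g$. By Lemma~\ref{lem:site} and \eqref{eq:mom}, the difference vanishes as $\delta\to0$ and then $\rho\to0$. By \eqref{eq:mom}, so does the difference of all mixed moments.
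\end{proof}

\subsection{Convergence to the free field}\label{sec:conv}

\begin{proof}[Proof of property (a) for rough $\cc$]
Fix $g_1,\dots,g_p\in C_c^\infty(\Omega)$ and $G=\prod_if_\delta(g_i)$. By \eqref{eq:mom}, the functions $x\mapsto\sE_D[f_\delta(x)G]$ are uniformly bounded. Pass to a subsequence along which they converge weakly to some $\varphi$, and along which $\sE_D\prod_{j\ne i}f_\delta(g_j)\to M_i$. Proposition~\ref{prop:ibp} gives $-\Delta\varphi=\sigma^2\sum_iM_ig_i$ in $\Omega$.

Let $x$ be within $\rho$ of $z\in\partial\Omega$, and fix $R$ so that $B(z,R)$ avoids the supports of the $g_i$. Let $E$ be the event that $\{f\ne0\}$ crosses $B(z,R)\setminus B(z,3\rho)$. On $E^c$, reflecting the $0$-cluster of $x$ leaves $G$ unchanged. So, with $m_x$ the conditional mean given the exterior of $B(x,\rho)$,
\[
|\sE_D[f_\delta(x)G]|=|\sE_D[m_xG;E]|\le C\,\sP_D[E]^{1/3}.
\]
By Lemma~\ref{lem:site}, $\varphi$ tends to zero at $\partial\Omega$. Therefore $\varphi=\sigma^2\sum_iM_i(-\Delta)^{-1}g_i$.

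This is Wick's recursion, so by induction all mixed moments converge to those of $\sigma\Phi_\Omega$. The case $p=2$ of \eqref{eq:mom} bounds $\sE_D\|f_\delta\|^2_{H^{-\epsilon}}$ for every $\epsilon>0$, which gives tightness. It also shows that a neighbourhood of $\partial\Omega$ contributes negligibly.

Finally, let $g\ge0$ have integral one and a small support. By roughness, a circuit of $\{f\ge1\}$ surrounds that support with probability at least $c$. Given the outermost such circuit, $f_\delta(g)\ge1$ with probability at least $1/2$. Hence $\sigma>0$.
\end{proof}

\subsection{The variance}

\begin{proof}[Proof of property (b) for rough $\cc$]
We return to lattice units. Take $x\in\Lambda$ with $|x|=3r+O(1)$. Apply Lemma~\ref{lem:renew} with $r/K$ in place of $r$, where $K=(\log r)^{C_1}$. By Lemma~\ref{lem:tight}(b) with a single pin, $\|f(x)-f(-x)\|_4\le C\log r$. So for $C_1$ large, the exceptional event contributes $O(1)$ to $\Gamma(2x)$.

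Under each $\PP_A$ of the mixture, put $h=f-s$, where $s$ is the level of the cuts. AM and Lemma~\ref{lem:tight} give
\[
\|h(\pm x)\|_2=\sqrt{v(r)}+O(\log K),\qquad \E_A[h(x)h(-x)]=O(\log^2K).
\]
Hence $\Gamma(2x)=2v(r)+o(\log r)$. By Proposition~\ref{prop:spec}, $v(r)=(\sigma^2/2\pi+o(1))\log r$.

Now let $D$ be finite and $d=d_\G(x,D^c)$. AM about $-\frac12$ gives $\Var_D(f(x))+\frac14\ge v(cd)$. If $D^c$ is connected, Lemma~\ref{lem:tight}(c) gives the matching bound $\|f(x)\|_2\le\sqrt{v(d)}+C$.

For general $D$, let $y\in D^c$ be nearest to $x$. The measure $\sP_D^{[1/2]}$ arises from the pinning $\{f(y)=1\}$ by requiring cuts. So AM gives $\sE_D^{[1/2]}(f(x)-\frac12)^2\le\mu[(f(x)-f(y))^2]+\frac14$. By \eqref{eq:sand}, sign symmetry and Proposition~\ref{prop:spec}, $\Var_D(f(x))\le(\sigma^2/\pi+o(1))\log d$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:range}]
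Rough parameters satisfy (GFF), which excludes (Loc). Every $\cc\le2$ is rough. By Theorem~\ref{thm:dich}, the parameters that are not rough satisfy (Loc) and form an open set. Propositions~\ref{prop:73} and~\ref{prop:367} give the two ranges.
\end{proof}

\end{document}
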